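\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[An elementary proof of the Gromov--Milman conjecture]{An elementary proof of the Dvoretzky type theorem for multivariate polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of the Gromov--Milman conjecture, first established by Dol'nikov and Karasev: a real homogeneous polynomial of even degree $d$ in sufficiently many variables is proportional to $|x|^d$ on some $k$-dimensional subspace. The proof is an induction on the degree combined with the colorful Carath\'eodory theorem, and it needs no algebraic topology. It also shows that, for fixed $d$, a number of variables polynomial in $k$ is enough.
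\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the following exact counterpart, for polynomials, of Dvoretzky's theorem~\cite{dvor1961} on almost round sections of convex bodies. It was posed in~\cite{mil1988}, became known as the Gromov--Milman conjecture, and was proved by Dol'nikov and Karasev~\cite[Theorem~1]{dolkar2011}. By a \emph{form} we mean a real homogeneous polynomial; zero is a form of every degree. On any Euclidean space we write $Q(x)=|x|^2$.

\begin{thm}
\label{round}
Let $d$ and $k$ be positive integers, $d$ even. There is a number $n(d,k)$ with the following property. If $n\ge n(d,k)$ and $f$ is a form of degree $d$ on $\mathbb R^n$, then
$$
f|_V=c\,Q^{d/2}|_V
$$
for some $k$-dimensional linear subspace $V\subseteq\mathbb R^n$ and some $c\in\mathbb R$.
\end{thm}

Before~\cite{dolkar2011} the theorem was known for $d=2$, for $k=2$~\cite{mil1988,mak1990}, and for the form $x_1^d+\dots+x_n^d$~\cite{sch1913,mil1988}. Its analogue for odd $d$, with the conclusion $f|_V=0$, is the real case of Birch's theorem~\cite{bir1957}. For convex bodies, where only approximate roundness is possible, a simple proof with polynomial dependence on the accuracy was recently found by Klartag and Moshe~\cite{klmo2026}.

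The proof in~\cite{dolkar2011} is the only earlier proof of the general case that we know. It first makes $f$ invariant under a large finite $2$-group by means of a Borsuk--Ulam type theorem, which rests on Carlsson's proof of the Segal conjecture~\cite{carl1984}. It then describes the invariant forms in terms of binary trees and makes them round by repeated averaging.

We avoid both the topology and the combinatorics by splitting off one factor $Q$ at a time.

\begin{defn}
A form $f$ on a Euclidean space is \emph{divisible on} a linear subspace $V$ if $f|_V=Q|_V\cdot g$ for some polynomial $g$ on $V$.
\end{defn}

\begin{thm}
\label{divisible}
Let $d,k,r$ be positive integers. There is a number $N(d,k,r)$ with the following property. Given at most $r$ forms with degrees in $\{1,\ldots,d\}$ on a Euclidean space of dimension at least $N(d,k,r)$, there is a $k$-dimensional linear subspace on which all of them are divisible.
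\end{thm}

To prove this we find many orthogonal subspaces between which the mixed terms of the given forms vanish modulo $Q$. This only imposes conditions of degree less than $d$, so induction applies. Then we rotate and rescale the subspaces so that the remaining terms cancel modulo $Q$.

The argument of~\cite{dolkar2011} gives no explicit value of $n(d,k)$. Keeping track of the dimensions in ours gives a polynomial bound.

\begin{thm}
\label{bound}
In Theorem~\ref{round} one can take $n(d,k)=k^{C(d)}$, where $C(d)=d^{\,d^2}$.
\end{thm}

The ingredients are classical. Removing mixed terms by induction on the degree is Brauer's method~\cite{bra1945}. In its original form it breaks down over $\mathbb R$, since it leads to equations of even degree (see the discussion in~\cite[\S1.2]{lasn2024}); our observation is that it works when ``equal to zero'' is replaced by ``divisible by $Q$''. Averaging over rotations, followed by the ordinary Carath\'eodory theorem, is used in~\cite{mil1988,dolkar2011}. We use B\'ar\'any's colorful version~\cite{bar1982} instead. It allows the restrictions of $f$ to the different subspaces to be unrelated, so no symmetry has to be produced beforehand. Applying B\'ar\'any's theorem to group orbits with zero mean is the idea of Sarkaria's proof of Tverberg's theorem~\cite{sar1992}. For systems of Hermitian forms, a similar scheme (successive diagonalization, then Tverberg's theorem) was used by Knill, Laflamme and Viola~\cite{klv2000}.

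\section{Reduction of Theorem~\ref{round} to Theorem~\ref{divisible}}

We use induction on the even number $d$, starting from the trivial case $d=0$. Put
\begin{equation}
\label{rec-n}
n(0,k)=k,\qquad n(d,k)=N\bigl(d,\,n(d-2,k),\,1\bigr).
\end{equation}
Let $d\ge2$ and $n\ge n(d,k)$. By Theorem~\ref{divisible} we have $f=Qg$ on a subspace $W$ of dimension $n(d-2,k)$, and $g$ is necessarily a form of degree $d-2$. By the inductive hypothesis $g=c\,Q^{d/2-1}$ on a $k$-dimensional subspace $V\subseteq W$. Hence $f=c\,Q^{d/2}$ on $V$. \qed

\section{The colorful Carath\'eodory theorem}

The one tool that we need is due to B\'ar\'any~\cite{bar1982}. For completeness we include the standard nearest point proof.

\begin{lem}
\label{colorful}
Let $A_1,\ldots,A_m$ be compact subsets of a real vector space of dimension less than $m$, each containing $0$ in its convex hull. Then there are points $a_i\in A_i$ and weights $w_i\ge0$ such that $\sum w_i=1$ and $\sum w_ia_i=0$.
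\end{lem}

\begin{proof}
Fix a scalar product. By compactness, among all convex combinations $\sum w_ia_i$ with $a_i\in A_i$ there is a point $p$ of least norm. Suppose that $p\ne0$, and consider any such representation $p=\sum w_ia_i$. Moving from $p$ towards $a_i$ cannot decrease the norm, so $\langle a_i,p\rangle\ge|p|^2$ for all $i$. Consequently no representation of $p$ has a zero weight: if $w_i=0$, we could replace $a_i$ by a point $a\in A_i$ with $\langle a,p\rangle\le0$.

Since $\sum w_i\langle a_i,p\rangle=|p|^2$, it follows that $\langle a_i,p\rangle=|p|^2$ for all $i$. Take a nontrivial linear relation $\sum c_ia_i=0$. Its scalar product with $p$ gives $\sum c_i=0$. Replace the weights by $w_i+tc_i$ and increase $t$ from $0$ until one of them vanishes. This gives a representation of $p$ with a zero weight, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{divisible}. The algebraic part}

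For polynomials on $\mathbb R^k$, the sign $\equiv$ denotes congruence modulo $Q$. A linear map $\sigma:\mathbb R^k\to V$ is a \emph{similarity} if $Q\circ\sigma=\lambda Q$ for some $\lambda\ge0$; the zero map is allowed. If $g$ is divisible on $V$, then clearly $g\circ\sigma\equiv0$ for every such $\sigma$.

We use induction on $d$, for all $r$ at once. For $d=1$ take $N(1,k,r)=k+r$ and a subspace on which all the given linear forms vanish. For $d\ge2$ put
\begin{equation}
\label{rec-N}
m=rk^d+1,\qquad N(d,k,r)=mk+N\bigl(d-1,\,k,\,r(mk)^{d-1}\bigr).
\end{equation}
We claim that there are pairwise orthogonal $k$-dimensional subspaces $V_1,\ldots,V_m$ such that, for each of the given forms $f$ and all similarities $\sigma_i:\mathbb R^k\to V_i$,
\begin{equation}
\label{additive}
f\circ(\sigma_1+\dots+\sigma_m)\equiv
\begin{cases}
f\circ\sigma_1+\dots+f\circ\sigma_m,&\text{if }\deg f=d,\\
0,&\text{if }\deg f<d.
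\end{cases}
\end{equation}

Suppose that $V_1,\ldots,V_{i-1}$ have been chosen, where $1\le i\le m$, and let $U$ be their sum. For $u\in U$ and $y\in U^\perp$, expand each given form in the monomials $u^\alpha$ in the coordinates of $u$:
\begin{equation}
\label{expansion}
f(u+y)=f(u)+f(y)+\sum_{0<|\alpha|<\deg f}u^\alpha g_{f,\alpha}(y).
\end{equation}
Consider on $U^\perp$ all the forms $g_{f,\alpha}$, together with those given forms $f$ that have degree less than $d$. Their degrees lie in $\{1,\ldots,d-1\}$. There are at most $r(mk)^{d-1}$ of them, because $\dim U<mk$ and there are at most $(\dim U+1)^{d-1}$ multi-indices with $0\le|\alpha|\le d-1$. By~\eqref{rec-N} and the inductive hypothesis, they are all divisible on some $k$-dimensional subspace of $U^\perp$. Take this subspace as $V_i$.

Now substitute $u=(\sigma_1+\dots+\sigma_{i-1})x$ and $y=\sigma_ix$ in~\eqref{expansion}. Since $g_{f,\alpha}\circ\sigma_i\equiv0$, we get
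$$
f\circ(\sigma_1+\dots+\sigma_i)\equiv f\circ(\sigma_1+\dots+\sigma_{i-1})+f\circ\sigma_i.
$$
Moreover, $f\circ\sigma_i\equiv0$ if $\deg f<d$. Summing over $i$ proves~\eqref{additive}.

\section{Proof of Theorem~\ref{divisible}. The geometrical part}

Let $f_1,\ldots,f_s$ be those of the given forms that have degree $d$, so $0\le s\le r$. Let $H$ be the space of forms of degree $d$ on $\mathbb R^k$ modulo the multiples of $Q$, and write $[h]$ for the class of $h$. Then $\dim H^s\le rk^d<m$. For $i=1,\ldots,m$ fix a linear isometry $\tau_i:\mathbb R^k\to V_i$ and consider the compact set
$$
A_i=\bigl\{\bigl([f_1\circ\tau_i\rho],\ldots,[f_s\circ\tau_i\rho]\bigr):\rho\in O(k)\bigr\}\subseteq H^s.
$$

The average $\int_{O(k)}f_j(\tau_i\rho x)\,d\rho$ over the Haar probability measure is a form of degree $d$ in $x$ that is constant on the unit sphere. So it is proportional to $Q^{d/2}$ if $d$ is even, and is zero if $d$ is odd. In both cases its class in $H$ is zero. Thus $0$ lies in the convex hull of every $A_i$. Lemma~\ref{colorful} gives $\rho_i\in O(k)$ and $w_i\ge0$, with $\sum w_i=1$, such that
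\begin{equation}
\label{cancel}
\sum_{i=1}^m w_i\,(f_j\circ\tau_i\rho_i)\equiv0\qquad(j=1,\ldots,s).
\end{equation}

Put $\sigma_i=w_i^{1/d}\tau_i\rho_i$ and $\sigma=\sigma_1+\dots+\sigma_m$. By~\eqref{additive}, \eqref{cancel} and homogeneity, $f\circ\sigma\equiv0$ for every given form $f$. Since the $V_i$ are pairwise orthogonal,
$$
Q\circ\sigma=\lambda Q,\qquad\text{where }\lambda=\sum_{i=1}^m w_i^{2/d}>0.
$$
Hence $\sigma$ is injective, and every $f\circ\sigma$ is a multiple of $Q\circ\sigma$. This means that all the given forms are divisible on the $k$-dimensional subspace $\sigma(\mathbb R^k)$. Theorems~\ref{divisible} and~\ref{round} are proved. \qed

\begin{rem}
Theorem~\ref{divisible} also handles any $r$ polynomials of degree at most $d$, homogeneous or not. Apply it to all their homogeneous components of positive degree, divide by $Q$, and repeat, noting that a divisible linear form is zero. If $n$ is large enough in terms of $d,k,r$, we obtain a $k$-dimensional subspace on which each of the polynomials is a polynomial in $Q$. For forms of odd degree this recovers Birch's theorem over $\mathbb R$, though with a weaker bound than the one in~\cite{dolkar2011}.
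\end{rem}

\section{Proof of Theorem~\ref{bound}}

For $k=1$ any line will do, so let $k\ge2$. We first check by induction on $d$ that the numbers defined by~\eqref{rec-N} satisfy
\begin{equation}
\label{N-bound}
N(d,k,r)\le\bigl(2rk^{d+1}\bigr)^{d!}.
\end{equation}
For $d=1$ this says that $k+r\le2rk^2$. For $d\ge2$ put $S=2rk^{d+1}$ and $r'=r(mk)^{d-1}$. Then $mk\le S$ and $2r'k^d\le S^d/k\le S^d/2$. Therefore
$$
N(d,k,r)=mk+N(d-1,k,r')\le S+\bigl(S^d/2\bigr)^{(d-1)!}\le S+S^{d!}/2\le S^{d!}.
$$

Since $n(d-2,k)\ge k\ge2$, formulas~\eqref{rec-n} and~\eqref{N-bound} give, for even $d\ge2$,
$$
n(d,k)\le n(d-2,k)^{(d+2)\,d!}.
$$
So $\log_k n(d,k)$ is at most the product of the numbers $(e+2)\,e!$ over $e=2,4,\ldots,d$. There are $d/2$ factors, each at most $d^{2d}$, and the product is at most $d^{\,d^2}$. \qed

\begin{rem}
We have not tried to optimize the exponent. The order of growth $k^d$ conjectured in~\cite{mil1988} (see~\cite[\S1]{dolkar2011}) is much smaller, and the present argument does not reach it.
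\end{rem}

\end{document}
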